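\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\der}{\mathrm{d}}
\newcommand{\sd}{\der^s}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\E}{\mathscr E}
\newcommand{\Rf}{\mathscr R}
\newcommand{\vd}{\nabla^{\mathrm v}}
\newcommand{\hd}{\nabla^{\mathrm h}}
\newcommand{\vdiv}{\operatorname{div}^{\mathrm v}}
\newcommand{\Hm}{\mathcal H^{2n-2}}
\DeclareMathOperator{\Lip}{Lip}

\title[Broken rays and several obstacles]{Broken ray tensor tomography\\with several reflecting obstacles}
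\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the broken ray transform is solenoidally injective, for all ranks and dimensions, when the rays reflect from finitely many strictly convex obstacles in a strictly convex domain of a Cartan--Hadamard manifold. Rays may be trapped and may touch the obstacles any number of times. More generally, the result holds in non-positive curvature if no trapped ray carries a flat Jacobi field, and this condition cannot be omitted. For functions and one-forms in non-trapping geometry, the absence of conjugate points can replace the curvature condition. Periodic rays in dispersing billiards are also covered. The main step is a Liv\v sic theorem with Lipschitz regularity for the broken geodesic flow.
\end{abstract}

\maketitle

\section{Introduction}

A broken ray on a Riemannian manifold~$M$ is a geodesic that is reflected by a designated part~$\Rf$ of the boundary.
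We ask how much of a symmetric tensor field is determined by its integrals over the broken rays that begin and end on the remaining part~$\E$.
These integrals cannot detect a symmetrized covariant derivative~$\sd h$ if~$h$ vanishes on~$\E$ and is invariant under reflection on~$\Rf$.
We show that this is the only loss of information for a large class of geometries, including any finite collection of disjoint strictly convex obstacles in a Euclidean ball.

The closest earlier result is due to Ilmavirta and Paternain~\cite{IP}.
They proved the statement for all ranks and dimensions in non-positive curvature, assuming that the reflector is strictly concave, that all rays have bounded length, and that no ray has two almost tangential reflections.
Functions on surfaces had been treated by Ilmavirta and Salo~\cite{IS}, and Jathar, Kar, and Railo~\cite{JKR} extended that work to twisted geodesics.
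These hypotheses leave room for only one obstacle, since a shortest segment between different obstacles is a trapped ray.
Eskin~\cite{Eskin} allowed several planar obstacles with corners, under restrictive assumptions.

The case of two smooth convex obstacles in the plane, at least one of them strictly convex, was raised in~\cite{I} and is the first open problem on obstacles in the survey~\cite{JR}.
The second problem there is to remove the curvature assumption.
We solve the first, and we solve the second for functions and one-forms.

In the absence of reflections, hyperbolic trapping was handled by Guillarmou~\cite{G} with microlocal tools for smooth flows, and closed manifolds were studied in~\cite{GK,CS,PSU}.
We claim nothing new when $\Rf=\emptyset$.
The local method of Uhlmann and Vasy~\cite{UV} and the recent preprints~\cite{Loc1,Loc2} concern unbroken geodesics, and their global results need a convex foliation or a non-trapping surface.

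The difficulty is the regularity of the solution~$u$ of the transport equation.
Integration along rays does not define~$u$ on the trapped set, and tangential rays, where the flow is not differentiable, may accumulate on that set.
We first prove a shadowing lemma for rays that keep a margin~$\eps$ from tangency.
The excluded set has measure~$O(\eps)$, and this is exactly what is needed to produce a solution of bounded variation as $\eps\to0$.
Its derivative is bounded apart from possible jumps across the tangential rays.
A jump would be carried by the flow to hypersurfaces of arbitrarily large area, so there are none, and~$u$ is Lipschitz.
We never need to know that the trapped set has measure zero.

Several ingredients are adaptations of classical ones.
Shadowing at points with a prescribed margin follows the pattern of Katok's closing lemma~\cite{K}, and our infimum over chains is a version of Ma\~n\'e's potential~\cite{Ma}, used here in the spirit of Liv\v sic~\cite{Li}.
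The measure estimate near tangencies and the transversality of past and future singularities are familiar from the ergodic theory of billiards~\cite{SC}.
The last step uses the Pestov identity of~\cite{IP}, applied to the tail of~$u$ as in the second proof there, together with an inequality from~\cite{PSU}.

\subsection{Notation}

Let $(M,g)$ be a smooth, compact, connected Riemannian manifold of dimension $n\geq2$.
Its boundary is the disjoint union of relatively open sets~$\E$ and~$\Rf$, either of which may be empty.
We write~$\nu$ for the outer unit normal, $\rho v=v-2\ip v\nu\nu$ for the reflection, and $\kappa(\xi,\xi)=-\ip{\nabla_\xi\nu}{\xi}$ for $\xi\in T\Rf$.
Thus~$\Rf$ is concave if $\kappa\geq0$.
Strict convexity and concavity always mean that the second fundamental form is definite.
A symmetric tensor field is identified with the function $f_x(v,\dots,v)$ on the unit sphere bundle~$SM$, and then~$\sd$ is the geodesic vector field~$X$.

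\begin{definition}
\label{def:disp}
The triplet $(M,g,\E)$ is \emph{dispersing} if
\begin{enumerate}
\item $\E$ is strictly convex,
\item the distance to~$\Rf$ is a convex function near~$\Rf$, and
\item $\Rf$ contains no complete geodesic of~$M$.
\end{enumerate}
\end{definition}

The last two conditions hold if~$\Rf$ is strictly concave.
By Riccati comparison, the second one also holds if $\kappa\geq0$ and the sectional curvature is non-positive.

Broken rays have unit speed and stop on~$\E$.
A \emph{reflection} is a transversal contact with~$\Rf$, at which the velocity changes by~$\rho$.
Through a tangential contact the ray continues as a geodesic.
A ray is \emph{regular} if it has no tangential contact with~$\Rf$, and \emph{complete} if it is defined on all of~$\R$.
The \emph{measured} rays are those with both ends on~$\E$ if $\E\neq\emptyset$, and the periodic ones if $\E=\emptyset$.

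A \emph{normal field} along a broken ray~$\gamma$ is a piecewise~$H^1$ field $W\perp\dot\gamma$ which satisfies $W(t+)=\rho W(t-)$ at reflections and is continuous elsewhere.
We allow one exception, which is void if~$\Rf$ is strictly concave: on each interval of tangential contact,~$W$ may be reflected once, at a point where $\kappa(\dot\gamma,\dot\gamma)=0$.
At a reflection we set
\[
TW=\ip W\nu\dot\gamma-\ip{\dot\gamma}\nu W\in T\Rf,
\qquad
B(W)=\frac{2\kappa(TW,TW)}{\abs{\ip{\dot\gamma}\nu}}\geq0.
\]
The value of~$B(W)$ is the same on both sides.
With $RW=R(W,\dot\gamma)\dot\gamma$ and $\beta\geq1$, let
\[
I_\beta(W)=\int\bigl(\abs{\dot W}^2-\beta\ip{RW}W\bigr)\,\der t+\beta\sum_{\text{reflections}}B(W).
\]
The form~$I_1$ is the index form of the broken ray.

\begin{definition}
A \emph{flat field} is a non-zero normal field along a complete broken ray with $\dot W=0$, $RW=0$, and $B(W)=0$ at every reflection.
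The triplet is \emph{$\beta$-positive} if there is $c>0$ such that $I_\beta(W)\geq c\int\abs W^2\,\der t$ for all normal fields on compact broken ray segments that vanish at both ends.
\end{definition}

A $\beta$-positive triplet is $1$-positive, since $I_1=(1-\beta^{-1})\int\abs{\dot W}^2+\beta^{-1}I_\beta$.
Because $\abs{TW}\geq\abs{\ip{\dot\gamma}\nu}\abs W$, a ray with a flat field has no reflection at a point where $\kappa>0$.
For strictly concave~$\Rf$, a flat field is therefore just a parallel normal Jacobi field along a complete \emph{unbroken} geodesic.

\subsection{The main results}

We call the broken ray transform \emph{solenoidally injective in order~$m$} if the following holds for every $k\geq1$.
A symmetric $m$-tensor field~$f$ of class~$C^k$ has zero integral over all measured rays if and only if $f=\sd h$, where~$h$ is a symmetric $(m-1)$-tensor field of class~$C^k$ with $h=0$ on~$\E$ and $h\circ\rho=h$ on~$\Rf$.
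For $m=0$ this means $f=0$.
The proofs use only the regular measured rays.

\begin{theorem}
\label{thm:main}
Let $(M,g,\E)$ be dispersing, with non-positive sectional curvature and no flat fields.
Then the broken ray transform is solenoidally injective in every order $m\geq0$.
\end{theorem}

This contains the theorem of~\cite{IP}, whose hypotheses exclude complete rays altogether.
It also contains the following case, which as far as we know is new even for functions and two obstacles in the Euclidean plane.

\begin{corollary}
\label{cor:CH}
Let~$M$ be obtained from a smooth, compact, strictly convex domain~$M_0$ in a Cartan--Hadamard manifold by removing the interiors of finitely many disjoint smooth convex bodies contained in $\operatorname{int}M_0$, and let $\E=\partial M_0$.
If all the bodies, with at most one exception, are strictly convex, then the broken ray transform is solenoidally injective in every order.
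\end{corollary}

Theorem~\ref{thm:main} follows from a statement with no sign condition on the curvature.
Put $\beta_0=1$ and $\beta_m=m(m+n-1)/(2m+n-2)$ for $m\geq1$, so that $\beta_1=1$.
These are the constants found in~\cite{PSU} for unbroken geodesics.

\begin{theorem}
\label{thm:index}
If $(M,g,\E)$ is dispersing and $\beta_m$-positive, then the broken ray transform is solenoidally injective in order~$m$.
\end{theorem}

\begin{corollary}
\label{cor:conj}
Suppose that~$\E$ is strictly convex,~$\Rf$ is strictly concave, no broken ray is complete, and no broken ray has conjugate points.
Then the broken ray transform is solenoidally injective in orders~$0$ and~$1$.
\end{corollary}

With $\E=\emptyset$, theorem~\ref{thm:main} applies to finite horizon Sinai billiards on flat tori of any dimension.
It gives the following infinitesimal rigidity of their length spectrum.

\begin{corollary}
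\label{cor:rigid}
In the setting of theorem~\ref{thm:main}, let $\E=\emptyset$ and $a\in C^2(\Rf)$.
Suppose that $\sum a\abs{\ip{\dot\gamma}\nu}=0$ for every regular periodic ray~$\gamma$, the sum being over its reflections.
Then~$a$ is the normal component of a Killing field of~$M$.
\end{corollary}

Twice this sum is the first variation of the length of~$\gamma$ when~$\Rf$ moves with normal velocity~$a$.
For planar Sinai billiards, Finamore and Leguil~\cite{FL} proved a non-linear rigidity theorem from a larger data set, which includes curves gliding along the obstacles.

One might hope to drop all dynamical hypotheses from theorem~\ref{thm:main}, but this is impossible.

\begin{proposition}
\label{prop:ex}
For every $n\geq2$ there is a dispersing triplet of non-positive curvature, with $\E\neq\emptyset$ and $\Rf\neq\emptyset$ strictly concave, for which solenoidal injectivity fails in every order.
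\end{proposition}

The example contains a whole band of rays with flat fields.
We do not know whether an isolated such ray can destroy injectivity.
We also do not treat orders $m\geq2$ under the sole assumption of no conjugate points, and we prove no stability estimate.

\subsection{Structure of the article}

Section~\ref{sec:prelim} collects the tools, states three lemmas, and deduces the results above from them.
Section~\ref{sec:index} deals with index forms and Jacobi fields, and section~\ref{sec:shadow} with shadowing.
The regularity lemma is proved in section~\ref{sec:reg} and the energy estimate in section~\ref{sec:pestov}.

\section{Preliminaries and proofs of theorems}
\label{sec:prelim}

From now on the triplet is dispersing, and constants~$C$ depend only on the geometry (and on~$m$ in section~\ref{sec:pestov}).

\subsection{Broken rays and Jacobi fields}

Let~$r$ be the distance to~$\partial M$, viewed also as a function on~$SM$.
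Choose $r_0>0$ so that in the collar $\{r\leq3r_0\}$ the function~$r$ is smooth, is convex near~$\Rf$, and satisfies $\ddot r\leq-C^{-1}(1-\dot r^2)$ along geodesics near~$\E$.
By definition~\ref{def:disp} and compactness, we may assume that geodesics in the collar have length at most some $L\geq1$.
The set
\[
O=\{z\in SM;\ r(z)>r_0\}
\]
is connected.
A geodesic tangent to~$\Rf$ stays in~$M$, since it is a limit of geodesics leaving~$\Rf$ transversally.
We use three elementary facts.
\begin{enumerate}
\item[(a)] A reflection increases~$\dot r$, so~$r$ is convex along a broken ray in the collar of~$\Rf$. Each visit to this collar contains at most one reflection or one interval of tangential contact.
\item[(b)] A ray entering the collar of~$\E$ from the inside goes on to meet~$\E$ transversally.
\item[(c)] In at least one time direction, the ray of a vector in the collar is an unbroken geodesic on which~$r$ is monotone and which within time~$L$ reaches $\{r=3r_0\}$ (near~$\Rf$) or~$\E$ (near~$\E$).
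\end{enumerate}

By~(a), reflections are uniformly separated in time, so limits of broken rays are broken rays.
Hence the broken geodesic flow~$\phi_t$ is continuous once~$v$ and~$\rho v$ are identified over~$\Rf$.
The exit time through~$\E$ is continuous by strict convexity.
The flow is smooth along regular segments with interior endpoints, and it preserves the Liouville measure~$\mu$.
A point of~$SM$ is \emph{escaping} if its ray has both ends on~$\E$, and \emph{trapped} if its ray is complete.
Since~$\mu$ is finite, almost every point is one or the other.
For $f\in C(SM)$ we use the continuous function
\[
F(z,t)=\int_0^tf(\phi_sz)\,\der s.
\]

Consider a variation~$z_s$ of the initial vector of a regular ray.
In the horizontal and vertical splitting, $\partial_s\phi_t(z_s)=bX+(J,\dot J)$, where~$b$ is constant and~$J$ is a normal field solving $\ddot J+RJ=0$ between reflections.
We call~$J$ a Jacobi field.
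A reflection time~$t_c$ varies according to
\begin{equation}
\label{eq:tc}
\partial_st_c+b=-\ip J\nu/\ip{\dot\gamma}\nu,
\end{equation}
and the reflection point moves with velocity $\xi=-TJ/\ip{\dot\gamma}\nu$.
Differentiating $v^+-v^-=-2\ip{v^-}\nu\nu$ and pairing with~$\xi$ shows that $\ip{\dot J}J$ jumps by~$B(J)$.
In the same way $\ip{\dot J_1}{J_2}$ jumps by the symmetric bilinear form associated with~$B$, so the Wronskian $\ip{J_1}{\dot J_2}-\ip{\dot J_1}{J_2}$ is constant.
Jacobi fields are continued smoothly through tangential contacts.
For a Lipschitz function~$\chi$ on $[t_0,t_1]$, integration by parts gives
\begin{equation}
\label{eq:energy}
I_1(\chi J)=\int_{t_0}^{t_1}\dot\chi^2\abs J^2\,\der t+\Bigl[\chi^2\ip{\dot J}J\Bigr]_{t_0}^{t_1}.
\end{equation}

\subsection{Operators on the sphere bundle}

Our conventions are those of~\cite{IP,PSU}.
The vertical and horizontal gradients are~$\vd$ and~$\hd$, and the adjoint of~$\vd$ is $-\vdiv$.
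The vertical Laplacian $\Delta=-\vdiv\vd$ has eigenvalues $\lambda_k=k(k+n-2)$, and~$u_k$ is the component of~$u$ of degree~$k$.
We have $X=X_++X_-$, where~$X_\pm$ changes the degree by~$\pm1$, and
\begin{equation}
\label{eq:comm}
[X,\vd]=-\hd,\qquad[X,\Delta]=2\vdiv\hd+(n-1)X.
\end{equation}
Norms and inner products are those of~$L^2(SM)$.
For a field $Z(x,v)\perp v$, put $TZ=\ip Z\nu v-\ip v\nu Z$ over~$\Rf$ and
\[
Q_\beta(Z)=\norm{XZ}^2-\beta(RZ,Z)+\beta\int_{SM|_\Rf}\kappa(TZ,TZ).
\]
The Pestov identity of~\cite[lemmas 8 and 9]{IP} states that
\begin{equation}
\label{eq:pestov}
\norm{\vd Xu}^2-(n-1)\norm{Xu}^2=Q_1(\vd u)
\end{equation}
for all $u\in C^2(SM)$ with $u=0$ on~$\E$ and $u\circ\rho=u$ on~$\Rf$.

\subsection{Proofs of the main results}

The three lemmas below are proved in the later sections.

\begin{lemma}
\label{lma:pos}
Under the hypotheses of theorem~\ref{thm:main} the triplet is $\beta$-positive for all $\beta\geq1$.
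Under those of corollary~\ref{cor:conj} it is $1$-positive.
\end{lemma}

\begin{lemma}
\label{lma:livsic}
Let the triplet be $1$-positive, and let $f\in C^1(SM)$ have zero integral over all regular measured rays.
Then there is $u\in\Lip(SM)$ with $u=0$ on~$\E$, $u\circ\rho=u$ on~$\Rf$, and
\begin{equation}
\label{eq:cocycle}
u(z)-u(\phi_tz)=F(z,t)
\end{equation}
along every broken ray.
In particular, $Xu=-f$.
\end{lemma}

\begin{lemma}
\label{lma:degree}
Let the triplet be $\beta_m$-positive and~$f$ a continuous tensor field of order~$m$.
Suppose $u\in\Lip(SM)$ satisfies $Xu=-f$, $u=0$ on~$\E$, $u\circ\rho=u$ on~$\Rf$, and $u(x,-v)=(-1)^{m+1}u(x,v)$.
Then $u_k=0$ for all $k\geq m$.
\end{lemma}

\begin{proof}[Proof of theorem~\ref{thm:index}]
If~$h$ satisfies the boundary conditions, the integral of~$\sd h$ over a measured ray telescopes to zero.
Conversely, let~$f$ have vanishing integrals and take~$u$ from lemma~\ref{lma:livsic}.
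The function $(-1)^{m+1}u(x,-v)$ has the same properties, so after averaging we may apply lemma~\ref{lma:degree}.
Thus $h=-u$ is a Lipschitz tensor field of order $m-1$ which satisfies $\sd h=f$ and the boundary conditions.
If $m=0$, then $u=0$ and $f=0$.

The regularity of~$h$ follows by a standard device.
Fix $x_0\in M$.
Choose finitely many unit vectors at~$x_0$, strictly inward if $x_0\in\partial M$, evaluation at which is an isomorphism on symmetric $(m-1)$-tensors.
Let~$y_j$ be points a short distance away in these directions.
For $x\in M$ near~$x_0$, the short geodesic from~$y_j$ to~$x$ lies in~$M$ and depends smoothly on~$x$.
By~\eqref{eq:cocycle}, the value of~$h_x$ on its final velocity is the value of the fixed tensor~$h_{y_j}$ on its initial velocity plus an integral of~$f$.
This is a~$C^k$ function of~$x$, and so $h\in C^k$.
\end{proof}

Theorem~\ref{thm:main} and corollary~\ref{cor:conj} now follow from lemma~\ref{lma:pos}.

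\begin{proof}[Proof of corollary~\ref{cor:CH}]
Geodesics of the ambient manifold leave every compact set, so the triplet is dispersing.
A ray with a flat field can reflect only from the exceptional body.
After such a reflection the distance to that body is convex and increasing, so the ray never reflects again.
It is therefore eventually an ambient geodesic and cannot be complete.
Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of corollary~\ref{cor:rigid}]
Extend~$a\nu$ to a~$C^2$ vector field~$Y$, viewed as a one-form.
The integral of~$\sd Y$ over a regular periodic ray is $2\sum a\abs{\ip{\dot\gamma}\nu}=0$.
Hence $\sd Y=\sd h$ for a one-form with $h(\nu)=0$, and $Y-h$ is the required Killing field.
\end{proof}

\begin{proof}[Proof of proposition~\ref{prop:ex}]
The mechanism is that of the example with two flat faces in~\cite{I}.
Give $[-3,3]\times\mathbb T^{n-1}$ the metric $\der x^2+a(x)^2\abs{\der y}^2$, where~$a$ is smooth, even, and convex, $a=1$ on $[-1,1]$, and $a'(3)>0$.
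The curvature is non-positive and the boundary~$\E$ is strictly convex.
Remove a small ball from $\{1<x<3\}$.
Let $f=p(x)\,\der y_1^m$, where $0\neq p\in C_c^\infty(-1,1)$ and $\int p=0$.
A measured ray crosses the band $\{\abs x\leq1\}$ with constant velocity, so each crossing contributes a multiple of $\int p=0$.
But~$f$ has non-zero integral over some closed geodesic in the $y_1$-direction, so it is not of the form~$\sd h$.
\end{proof}

\section{Index forms and Jacobi fields}
\label{sec:index}

\subsection{A compactness lemma}

A \emph{chain} is a succession of regular broken ray segments.
At each \emph{jump time}~$t_i$ the lifted curve passes from the final vector~$z_i^-$ of one segment to the initial vector~$z_i^+$ of the next.
The size of the jump is $d_i=d(z_i^-,z_i^+)$.
We require that $r(z_i^\pm)>r_0/2$ and that jump times be more than~$1/2$ apart.
An \emph{open} chain has finitely many jumps and both ends on~$\E$.
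A \emph{closed} chain is periodic, and integrals and sums over it are taken over one period.

\begin{lemma}
\label{lma:compact}
Let~$\gamma_k$ be broken rays, or chains whose jump sizes tend to zero, defined on intervals containing~$0$.
Let~$W_k$ be normal fields along their segments.
Suppose that on every bounded time interval $\sup\abs{W_k}$, $\int\abs{\dot W_k}^2$, and $\sum B(W_k)$ are bounded, and the discontinuities of~$W_k$ at the jumps tend to zero.
Then a subsequence converges to a normal field~$W$ along a broken ray~$\gamma$, and $\abs{W_k}\to\abs W$ locally uniformly.
On bounded open intervals the term $\int\ip{RW}W$ converges, and the terms $\int\abs{\dot W}^2$ and $\sum B(W)$ are lower semicontinuous.
\end{lemma}

\begin{proof}
By continuity of the flow we may assume that $\gamma_k\to\gamma$.
The times at which~$\gamma_k$ jumps or~$W_k$ is reflected are uniformly separated, and we may assume that they converge.
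Between them we extract a limit, uniformly and weakly in~$H^1$.
The limit is continuous across the limits of jump times.
Each reflection of~$\gamma$ is a limit of reflections of~$\gamma_k$, and the corresponding terms~$B$ converge.

Any other sequence of reflections tends to a tangential contact with some velocity~$v$.
There $TW_k\to\pm\ip W\nu v$ and $\ip{\dot\gamma_k}\nu\to0$, so the bound on~$B(W_k)$ forces $\ip W\nu^2\kappa(v,v)=0$.
Thus either~$W$ is continuous at this time, or it is reflected at a point with $\kappa(v,v)=0$.
Exceptional reflections of~$W_k$ converge to points of the latter kind.
By~(a) there is at most one such time in each interval of contact, so~$W$ is a normal field.
The terms~$B$ lost in the limit are non-negative.
\end{proof}

\subsection{Positivity}

\begin{proof}[Proof of lemma~\ref{lma:pos}]
Assume first the hypotheses of theorem~\ref{thm:main}.
All three terms of~$I_1$ are non-negative, and $I_\beta\geq I_1$.
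We claim that for some $\ell,c>0$ we have $I_1(W)\geq c\int\abs W^2$ on all segments of length~$\ell$, with no condition at the ends.
Otherwise there are fields~$W_k$ on segments $[-k/2,k/2]$ with $\max\abs{W_k}=1$ and $I_1(W_k)\leq k^{-2}$.
The oscillation of~$\abs{W_k}$ is at most~$k^{-1/2}$.
Lemma~\ref{lma:compact} gives a unit normal field along a complete ray for which all three terms vanish.
Since~$R$ is semidefinite, this field is flat, a contradiction.
A longer segment is covered with multiplicity at most two by segments of length~$\ell$.
On a shorter one, the Poincar\'e inequality applies to~$\abs W$ if~$W$ vanishes at the ends.

Now assume the hypotheses of corollary~\ref{cor:conj}.
On a segment $[t_0,t_1]$, let~$A$ be the matrix of Jacobi fields with $A(t_0)=0$ and $\dot A(t_0)=\operatorname{Id}$.
It is invertible on $(t_0,t_1]$, and $\dot AA^{-1}$ is symmetric, solves the Riccati equation, and jumps by~$B$ at reflections.
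Therefore $I_1(W)=\int\abs{\dot W-\dot AA^{-1}W}^2>0$ for every non-zero~$W$ vanishing at both ends.
Since no ray is complete, the lengths of rays are bounded by compactness.
If $1$-positivity failed, there would be fields~$W_k$ vanishing at the ends with $\int\abs{W_k}^2=1$ and $I_1(W_k)\leq1/k$.
Lemma~\ref{lma:compact} would give a non-zero limit that vanishes at the ends and has $I_1(W)\leq0$.
\end{proof}

\subsection{Jacobi fields along chains}

Until the end of section~\ref{sec:reg} the triplet is $1$-positive with constant~$c$, and we set $\alpha=\sqrt c/3$.

Fix finitely many flow boxes in the interior of~$SM$, that is, charts $(y^0,y')\in\R\times\R^{2n-2}$ in which $X=\partial/\partial y^0$.
We choose them smooth up to their closures, and so that every ball of a fixed small radius centred in $\{r\geq r_0/2\}$ lies in one of them.
To each small jump we assign a box containing such a ball about~$z_i^+$.
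A \emph{piecewise Jacobi field} along a chain is a Jacobi field on each segment.
It defines tangent vectors~$\zeta_i^\pm$ at~$z_i^\pm$, and its \emph{mismatch} at~$t_i$ is $\abs{\der y'(\zeta_i^+)-\der y'(\zeta_i^-)}$.

\begin{lemma}
\label{lma:green}
There are $\eps_0,C>0$ with the following property.
Let~$J$ be a piecewise Jacobi field along an open or closed chain with at least one jump, all jumps having size at most~$\eps_0$.
Let $\omega(t)>0$ be such that $\log\omega$ is $\alpha$-Lipschitz and the mismatch at each~$t_i$ is at most~$\omega(t_i)$.
Assume that~$J$ vanishes at the ends of an open chain, and that~$J$ and~$\omega$ are periodic on a closed one.
Then $\abs J+\abs{\dot J}\leq C\omega$.
\end{lemma}

\begin{proof}
Jumps, reflections, and endpoints are uniformly separated in time, and $\ddot J=-RJ$ between them.
Hence $\abs{\dot J(t)}\leq C\sup_{\abs{s-t}\leq1}\abs{J(s)}$, and it suffices to bound~$\abs J$.

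If the claim fails, there are examples with jump sizes at most~$1/k$ and $\max\abs{J_k}/\omega_k\geq k$.
Shift time so that the maximum is attained at~$0$, and scale~$J_k$ and~$\omega_k$ so that $\abs{J_k(0)}=1$.
Then $\abs{J_k(t)}\leq e^{\alpha\abs t}$, and the mismatches tend to zero on bounded intervals.
The terms~$B(J_k)$ are jumps of $\ip{\dot J_k}{J_k}$, so they are locally bounded.
Lemma~\ref{lma:compact} gives a normal field~$W$ along a broken ray, with $\abs{W(0)}=1$ and $\abs W\leq e^{\alpha\abs t}$, which vanishes at any endpoints.

Let~$\chi$ be Lipschitz with compact support.
When we sum~\eqref{eq:energy} over the segments, the terms at the jumps cancel up to~$o(1)$.
Thus
\[
c\int\chi^2\abs W^2\leq I_1(\chi W)\leq\liminf_kI_1(\chi J_k)=\int\dot\chi^2\abs W^2.
\]
Taking $\chi=\max(e^{-2\alpha\abs t}-\delta,0)$ and letting $\delta\to0$ gives $c\leq4\alpha^2$, which is false.
\end{proof}

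\section{Shadowing}
\label{sec:shadow}

\subsection{The margin from tangency}

Let~$\tilde r$ be a smooth function on~$M$ that equals~$r$ near~$\Rf$ and is positive off~$\Rf$.
The function
\[
q=\tilde r+(X\tilde r)^2
\]
vanishes exactly on the set~$\mathcal G$ of unit vectors tangent to~$\Rf$.
It equals~$\ip v\nu^2$ over~$\Rf$ and satisfies $\abs{Xq}\leq C\sqrt q$.
For $0<\eps\leq1$, let
\[
G_\eps=\{z\in O;\ q(\phi_tz)\geq\eps e^{-\alpha\abs t}\text{ whenever $\phi_tz$ is defined}\}.
\]
Points of~$G_\eps$ lie on regular rays.

\begin{lemma}
\label{lma:measure}
For every $T\geq0$, the set of~$z$ such that $q(\phi_tz)<\eps e^{-\alpha\abs t}$ for some $\abs t\geq T$ has measure at most $C\eps e^{-\alpha T}$.
In particular, $\mu(O\setminus G_\eps)\leq C\eps$.
\end{lemma}

\begin{proof}
The function~$\sqrt q$ is uniformly Lipschitz along rays.
If~$\delta$ is small and $q(\phi_tz)<\delta$ for some $t\in[k,k+1]$, then $q(\phi_tz)<4\delta$ on a subinterval of $[k-1,k+2]$ of length $\sqrt\delta/C$.
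We have $\mu\{q<4\delta\}\leq C\delta^{3/2}$, and~$\phi_t$ preserves~$\mu$.
By Fubini's theorem the set of such~$z$ has measure at most~$C\delta$.
This bound is trivial if~$\delta$ is not small.
Now sum over $k\in\mathbb Z$, with~$\delta$ comparable to $\eps e^{-\alpha\abs k}$.
\end{proof}

\subsection{Removing the jumps}

An \emph{$\eps$-chain} is an open or closed chain whose jump times are at least~$1$ apart, with $z_i^\pm\in G_\eps$ and $d_i<\eta\eps$.
The constant~$\eta$ is fixed by the next lemma.

\begin{lemma}
\label{lma:shadow}
There are $\eta,C_0>0$, independent of~$\eps$, such that for every open (closed) $\eps$-chain~$\gamma$ there is a regular broken ray~$\tilde\gamma$ which has both ends on~$\E$ (is periodic) and satisfies
\[
\Bigl|\int_\gamma f-\int_{\tilde\gamma}f\Bigr|\leq C_0\norm f_{C^1}\sum_id_i
\qquad\text{for all }f\in C^1(SM).
\]
\end{lemma}

\begin{proof}
We may assume that some~$d_i$ is positive.
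We deform $\gamma=\gamma^0$ through chains~$\gamma^s$ subject to the following conditions.
Endpoints on~$\E$ stay fixed as points of~$M$, each $y^0(z_i^+(s))$ stays fixed, and in the coordinates of the assigned box
\[
z_i^-(s)-z_i^+(s)=(1-s)(z_i^--z_i^+).
\]
The unknowns are the initial vectors and the lengths of the segments.
A closed chain with~$k$ jumps gives $(2n-1)k$ equations in as many unknowns, and an open chain gives~$n$ more of each.
An element of the kernel of the linearized system defines a piecewise Jacobi field with no mismatch which vanishes at any endpoints.
This field is zero by lemma~\ref{lma:green}, applied with arbitrarily small constant~$\omega$.
The initial vectors and the lengths then do not vary either.
So the implicit function theorem continues~$\gamma^s$ smoothly as long as it is a chain with jumps smaller than~$\eps_0$ inside the assigned boxes.

\emph{The size of the deformation.}
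Let~$J$ be the piecewise Jacobi field of the deformation at parameter~$s$, and let~$\delta(t)$ be the distance from~$t$ to the nearest jump time of~$\gamma^s$.
The mismatch at~$t_i$ is at most~$Cd_i$, so lemma~\ref{lma:green} gives
\begin{equation}
\label{eq:J}
\abs J+\abs{\dot J}\leq C\omega,
\qquad
\omega(t):=\max_id_ie^{-\alpha\abs{t-t_i}}\leq\eta\eps e^{-\alpha\delta(t)}.
\end{equation}
It follows that $\abs{\partial_sz_i^\pm}\leq C\omega(t_i)$.
Parametrize a segment by $[0,T]$ and write its variation as $bX+(J,\dot J)$.
The numbers~$b$ and $b+\partial_sT$ are the $X$-components of the variations of its two end vectors.
They are bounded by~$C\omega$ at the respective ends, and they vanish at an end on~$\E$.
Hence jump points and lengths change at a rate at most~$C\eta\eps$.
For small~$\eta$, all requirements on the jumps persist with room to spare for $s\leq1$.
By~(b), no new contact with~$\E$ appears and the ends remain transversal.
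Only a tangency with~$\Rf$ could stop the deformation.

\emph{The margin persists.}
For a fixed segment, let
\[
\Theta(s,t)=e^{\alpha\delta(t)}q(\gamma^s(t),\dot\gamma^s(t)),
\qquad
\theta(s)=\min_t\Theta(s,t).
\]
The function~$\theta$ is locally Lipschitz and bounded by $\max q$, and $\theta(0)\geq\eps$ because $z_i^\pm\in G_\eps$.
Take~$s$ at which~$\theta$ is differentiable, and a minimizing time~$t$.
If we let~$t$ move smoothly with the parameter, then~$\Theta$ touches~$\theta$ from above.
So~$\abs{\theta'(s)}$ is at most the rate of change of~$\Theta$ along any such motion.

If~$t$ is an end of the segment, we follow that end.
If it is neither an end nor a reflection time, we take $\partial_st=-b$.
In both cases~$q$ changes at a rate at most~$C\omega(t)$ and~$\delta$ at a rate at most~$C\eta\eps$.
By~\eqref{eq:J}, $\Theta$ changes at a rate at most~$C\eta\eps$.

If~$t$ is a reflection time, we follow the reflection.
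There $\sqrt q=\abs{\ip{\dot\gamma}\nu}$, so~\eqref{eq:tc} gives $\abs{\partial_st+b}\leq C\omega/\sqrt q$.
Since $\abs{Xq}\leq C\sqrt q$, the rate of change of~$q$ is still at most~$C\omega$.
The additional contribution of the weight is at most $C\Theta\omega/\sqrt q=C\sqrt q\,e^{\alpha\delta}\omega\leq C\eta\eps$.

Thus $\abs{\theta'}\leq C\eta\eps$, and $\theta\geq\eps/2$ if~$\eta$ is small.
Limits of the chains~$\gamma^s$ therefore have regular segments, and the deformation reaches $s=1$.
We put $\tilde\gamma=\gamma^1$.

\emph{The integrals.}
On a segment with reflection times~$t_c$ we have
\begin{align*}
\partial_s\int_0^Tf\,\der t
&=\int_0^T\der f(J,\dot J)\,\der t+(b+\partial_sT)f|_{t=T}-bf|_{t=0}\\
&\quad+\sum_c(\partial_st_c+b)\bigl(f|_{t_c-}-f|_{t_c+}\bigr).
\end{align*}
The difference in the last sum is at most $C\norm f_{C^1}\abs{\ip{\dot\gamma}\nu}$, which cancels the denominator in~\eqref{eq:tc}.
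Summing over the segments, we obtain
\[
\Bigl|\partial_s\int_{\gamma^s}f\Bigr|
\leq C\norm f_{C^1}\Bigl(\int\omega\,\der t+\sum_i\omega(t_i)+\sum_c\omega(t_c)\Bigr)
\leq C\norm f_{C^1}\sum_id_i,
\]
because jumps and reflections are uniformly separated.
Integration in~$s$ finishes the proof.
\end{proof}

\section{Regularity of integral functions}
\label{sec:reg}

In this section~$f$ is as in lemma~\ref{lma:livsic}, and we abbreviate $\norm f=\norm f_{C^1}$.
By scaling we may assume that~$\norm f$ is as small as we like.
We construct~$e^{iu}$ before~$u$, because it is bounded from the outset.

\subsection{Solutions at a fixed scale}

A trapped point $z\in G_\eps$ is \emph{recurrent} if it is a limit of points $\phi_{t_k}z\in G_\eps$, both along a sequence $t_k\to\infty$ and along a sequence $t_k\to-\infty$.
By Poincar\'e recurrence there is a Borel set $G_\eps'\subset G_\eps$ of full measure in~$G_\eps$ whose points are escaping or recurrent.
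For escaping~$z$, let~$\tau(z)$ be the forward exit time.

\begin{lemma}
\label{lma:scale}
There is a Borel function $w_\eps\colon O\to\mathbb C$ with $\abs{w_\eps}\in\{0,1\}$ such that for $z,z'\in G_\eps'$:
\begin{enumerate}
\item $\abs{w_\eps(z)-w_\eps(z')}\leq C_0\norm f\,d(z,z')$ if $d(z,z')<\eta\eps$;
\item $w_\eps(z)=e^{iF(z,t)}w_\eps(z')$ if $z'=\phi_tz$;
\item $w_\eps(z)=e^{iF(z,\tau(z))}$ if~$z$ is escaping, and $\abs{w_\eps(z)}=1$ if $\E=\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let~$*$ stand for~$\E$ if $\E\neq\emptyset$, and for a chosen point of~$G_\eps'$ otherwise.
A \emph{path} is a finite succession of regular segments, with jumps as in an $\eps$-chain, in which every segment without an end on~$\E$ has length at least~$1$.
Its \emph{cost} is $\int f+C_0\norm f\sum d_i$.
A path from~$*$ to~$*$ is an open or closed $\eps$-chain.
By lemma~\ref{lma:shadow} its cost is non-negative, and the same is true with~$-f$ in place of~$f$.

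Let~$A$ be the set of $z\in G_\eps'$ for which there are paths from~$*$ to~$z$ and from~$z$ to~$*$.
For $z\in A$, let~$u_\eps(z)$ be the infimum of the costs of paths from~$z$ to~$*$.
It is finite, since each such path can be appended to a fixed path from~$*$ to~$z$.
An escaping point $z\in G_\eps'$ belongs to~$A$, and its own past is a path from~$*$ of cost $-F(z,\tau(z))$.
Hence $u_\eps(z)=F(z,\tau(z))$.

Let $z\in A$ be recurrent, with $z_k=\phi_{t_k}z\to z$ and $t_k\to\infty$.
For large~$k$, the loop that flows from~$z$ to~$z_k$ and jumps back to~$z$ can be inserted any number of times into a path from~$*$ to~$*$ through~$z$.
Its cost is therefore non-negative, for both~$f$ and~$-f$.
This gives
\begin{equation}
\label{eq:loop}
\abs{F(z,t_k)}\leq C_0\norm f\,d(z_k,z)\to0.
\end{equation}

Next let $z\in G_\eps'$, $z'\in A$, and $d(z,z')<\eta\eps$.
We claim that $z\in A$ and
\begin{equation}
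\label{eq:near}
u_\eps(z)\leq u_\eps(z')+C_0\norm f\,d(z,z').
\end{equation}
If~$z$ is escaping, follow its past from~$\E$ to~$z$, jump to~$z'$, and continue to~$*$.
The non-negativity of all such costs is~\eqref{eq:near}.
If~$z$ is recurrent, flow from~$z$ to~$z_k$, jump to~$z'$, and continue to~$*$.
Backward recurrence gives a path from~$*$ to~$z$ in the same way.
So $z\in A$, and~\eqref{eq:near} follows from~\eqref{eq:loop} as $k\to\infty$.

Finally, let~$z$ and $z'=\phi_tz$ be trapped points of~$G_\eps'$, with $t>0$.
Suppose $z'\in A$.
Flowing from~$z$ to~$z'$ extends any path from~$z'$ to~$*$.
A path from~$*$ to~$z'$ can be continued by jumping to a nearby point in the distant past of~$z'$ and flowing to~$z$.
Thus $z\in A$ and $u_\eps(z)\leq F(z,t)+u_\eps(z')$.
Suppose conversely that $z\in A$.
Paths from~$*$ to~$z$ extend to~$z'$, and we can flow from~$z'$ to~$z_k$, jump to~$z$, and continue to~$*$.
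Thus $z'\in A$, and~\eqref{eq:loop} gives $u_\eps(z')\leq-F(z,t)+u_\eps(z)$.

If $\E\neq\emptyset$, set $w_\eps=e^{iu_\eps}$ on~$A$ and $w_\eps=0$ elsewhere.
If $\E=\emptyset$, the existence of paths in both directions is an equivalence relation on~$G_\eps'$; it is reflexive by recurrence.
Choose a point~$*$ in each class, set $w_\eps=e^{iu_\eps}$ on that class, and set $w_\eps=0$ off~$G_\eps'$.
In both cases the three properties have been verified, and the first one implies measurability.
\end{proof}

\subsection{A solution of bounded variation}

Let~$S_T$ be the set of $z\in O$ with $\phi_tz\in\mathcal G$ for some $\abs t\leq T$.
It is closed in~$O$.
Put $S=\bigcup_TS_T$.

\begin{lemma}
\label{lma:BV}
There is $w\in BV(O)$ with $\abs w\in\{0,1\}$ which satisfies property~(3) of lemma~\ref{lma:scale} almost everywhere, and for each~$t$ satisfies
\begin{equation}
\label{eq:w}
w(z)=e^{iF(z,t)}w(\phi_tz)
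\qquad\text{for almost every }z\in O\cap\phi_{-t}O.
\end{equation}
Moreover, $\abs{Dw}\leq C\norm f\,\mu$ on $O\setminus S$.
\end{lemma}

\begin{proof}
Using a fixed finite atlas and a partition of unity, mollify~$w_\eps$ at a scale that is a small multiple of~$\eta\eps$, and call the result~$\tilde w_\eps$.
At this scale, the values of~$w_\eps$ at two points differ by at most $C\norm f\eps$ if both points lie in~$G_\eps'$, and by at most~$2$ otherwise.
For open sets $U'\Subset U\subset O$ and small~$\eps$ we therefore have
\[
\norm{\tilde w_\eps-w_\eps}_{L^1(U')}+\eps\norm{\der\tilde w_\eps}_{L^1(U')}
\leq C\eps\norm f\,\mu(U)+C\mu(U\setminus G_\eps),
\]
with~$C$ independent of~$U$ and~$U'$.
By lemma~\ref{lma:measure} and compactness in~$BV$ \cite[theorem 3.23]{AFP}, a sequence of the bounded functions~$w_\eps$ converges in~$L^1(O)$ to some~$w$ as $\eps\to0$.
Lower semicontinuity gives
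\begin{equation}
\label{eq:var}
\abs{Dw}(U)\leq C\norm f\,\mu(U)+C\limsup_{\eps\to0}\eps^{-1}\mu(U\setminus G_\eps).
\end{equation}
In particular, $\abs{Dw}(O)<\infty$.
Properties~(2) and~(3) pass to the limit, because~$\phi_t$ preserves~$\mu$ and $\mu(O\setminus G_\eps')\to0$.

If $U\Subset O\setminus S_T$, then $q(\phi_tz)$ is bounded away from zero for $z\in U$ and $\abs t\leq T$.
By lemma~\ref{lma:measure}, the last term of~\eqref{eq:var} is then at most $Ce^{-\alpha T}$.
Given a compact set $K\subset O\setminus S$, we shrink~$U$ to~$K$ and then let $T\to\infty$.
This yields $\abs{Dw}(K)\leq C\norm f\,\mu(K)$.
\end{proof}

\subsection{Absence of jumps}

We use two facts about a function~$w$ of bounded variation in dimension $2n-1$ \cite[lemma 3.76 and theorem 3.77]{AFP}.
The measure~$\abs{Dw}$ vanishes on $\Hm$-null sets.
On a smooth hypersurface it equals $\abs{w^+-w^-}\,\Hm$, where~$w^\pm$ are the one-sided traces.

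\begin{lemma}
\label{lma:jump}
We have $\abs{Dw}(S)=0$.
\end{lemma}

\begin{proof}
Write $S=S^+\cup S^-$, according to whether a tangency occurs in the future or in the past.
Consider the pairs $(z_0,t)\in\mathcal G\times(0,\infty)$ for which $\phi_{-t}z_0\in O$ and the ray from this point to~$z_0$ has no tangential contact before its final visit to the collar.
During that visit the ray is unbroken by~(a).
These pairs therefore form an open set of dimension $2n-2$, on which $\Phi(z_0,t)=\phi_{-t}z_0$ is smooth.
The image of~$\Phi$ is~$S^+$.

Near~$\Rf$ we have $\mathcal G=\{r=Xr=0\}$.
So~$\Phi$ is an immersion exactly where $X^2r=\kappa(z_0,z_0)>0$.
By the area formula its critical values are $\Hm$-null, and we discard them.
The rest of~$S^+$ is covered by countably many embedded hypersurfaces $\Sigma\subset S^+$, the images of small sets of regular points of~$\Phi$.

Let $z=\Phi(z_0,t_+)\in\Sigma$.
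Since $T\mathcal G\oplus\R X=\ker\der r$ at~$z_0$, the space~$T_z\Sigma$ consists of the variations whose Jacobi fields satisfy $\ip{J(t_+)}\nu=0$.
Let~$J_z$ be the Jacobi field with $J_z(t_+)=0$ and $\dot J_z(t_+)=\nu$.
Then the Wronskian with~$J_z$ is a conormal of~$\Sigma$ at~$z$.
The same description applies to~$S^-$.

Suppose that hypersurfaces of~$S^+$ and~$S^-$ were tangent at a common point.
Their Jacobi fields would be proportional, and we would have a non-zero Jacobi field vanishing at both tangencies.
By~\eqref{eq:energy} this contradicts $1$-positivity.
All intersections are therefore transversal, and $\Hm(S^+\cap S^-)=0$.
By symmetry it remains to show that $\abs{Dw}(\Sigma\setminus S^-)=0$.

If the past of $z\in\Sigma\setminus S^-$ reaches~$\E$, then almost every nearby point is escaping.
Near~$z$, the function~$w$ is then the exponential of~$-i$ times the integral of~$f$ over the past.
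This is a~$C^1$ function, so it has no jump.
We are left with the set $\Sigma_0\subset\Sigma$ of points whose past is regular and infinite.

Let $N_z(t)=(\abs{J_z(t)}^2+\abs{\dot J_z(t)}^2)^{1/2}$, which is the norm of the conormal transported to~$\phi_tz$.
For $t>0$, the map~$\phi_{-t}$ is a volume preserving diffeomorphism on a neighbourhood of $\Sigma_0\cap\phi_tO$.
It multiplies the area element of~$\Sigma$ by $N_z(-t)/N_z(0)$, and by~\eqref{eq:w} it preserves $\abs{w^+-w^-}$.
Hence
\begin{equation}
\label{eq:area}
\int_{\Sigma_0}1_O(\phi_{-t}z)\frac{N_z(-t)}{N_z(0)}\,\der\abs{Dw}(z)\leq\abs{Dw}(O)
\qquad\text{for all }t>0.
\end{equation}

Fix $z\in\Sigma_0$ and apply~\eqref{eq:energy} to~$J_z$, with $\chi=1$ on $[-T,t_+]$ and~$\chi$ decreasing linearly to zero at $-T-1$.
By $1$-positivity,
\[
c\int_{-T}^{t_+}\abs{J_z}^2\,\der t\leq\int_{-T-1}^{-T}\abs{J_z}^2\,\der t.
\]
The left side thus grows geometrically, and $\max_{[-T-1,-T]}\abs{J_z}\to\infty$ as $T\to\infty$.
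By~(b) and~(c), a time at which this maximum is attained lies on an unbroken piece of the ray, of bounded length, which spends time at least~$r_0$ in~$O$.
Along such a piece~$N_z$ changes only by a bounded factor.
So for a constant~$L'$ we have
\[
\int_{T-L'}^{T+L'}1_O(\phi_{-t}z)N_z(-t)\,\der t\to\infty.
\]
Integrating~\eqref{eq:area} over $[T-L',T+L']$ and using Fatou's lemma, we conclude that $\abs{Dw}(\Sigma_0)=0$.
\end{proof}

\subsection{The Lipschitz solution}

\begin{proof}[Proof of lemma~\ref{lma:livsic}]
By lemmas~\ref{lma:BV} and~\ref{lma:jump}, $w$ has a locally Lipschitz representative with $\abs{\der w}\leq C\norm f$.
If $\E\neq\emptyset$, then~$w$ is close to~$1$ on the non-empty open set of points in~$O$ that reach~$\E$ within time~$L$ along the collar.
If $\E=\emptyset$, we multiply~$w$ by a constant so that it equals~$1$ somewhere.
The set~$O$ is connected and has finite intrinsic diameter, and~$\norm f$ is small.
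Therefore $w=e^{iu}$ on~$O$, with $\abs u\leq1$ and $\abs{\der u}\leq C\norm f$.
Set $u=0$ on~$\E$.

Consider a ray segment each of whose ends lies in~$O$ or on~$\E$.
By~\eqref{eq:w}, property~(3), the hypothesis on~$f$, and continuity, \eqref{eq:cocycle} holds on it modulo~$2\pi$.
If the segment has length at most~$3L$, both sides are smaller than~$\pi$ in absolute value, so they are equal.
By~(c), every point is within time~$L$ of~$O$ or~$\E$ along its ray.
Thus~\eqref{eq:cocycle} extends~$u$ consistently to~$SM$ and then holds along all rays.
It remains to bound~$\der u$ in the interior of the collar.

Near an interior point of the collar of~$\Rf$, we have $u(z)=F(z,t)+u(\phi_tz)$ for a fixed~$t$ with $\abs t\leq L$, where the segment is unbroken and ends in~$O$.
This gives a uniform local Lipschitz bound.

In the collar of~$\E$ we argue as in~\cite{IP}.
Here $u(z)=F(z,\tau(z))$, where~$\tau$ is the forward or backward exit time provided by~(c).
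The only term of~$\der u$ that is not obviously bounded is $f(x,v)\,\der\tau$, where~$(x,v)$ is the exit vector, and $\abs{\der\tau}\leq C/\abs{\ip v\nu}$.
The averages of~$f$ over short chords vanish, so $f=0$ on vectors tangent to~$\E$.
Hence $\abs{f(x,v)}\leq C\norm f\abs{\ip v\nu}$, and this term is bounded too.

So~$u$ extends from the interior to a Lipschitz function on~$SM$.
The boundary conditions follow from~\eqref{eq:cocycle} along rays transversal to the boundary, and then everywhere by continuity.
\end{proof}

\section{A Pestov estimate for Lipschitz functions}
\label{sec:pestov}

\subsection{Integrating the index form}

\begin{lemma}
\label{lma:Q}
Let the triplet be $\beta$-positive with constant~$c$.
If $u\in\Lip(SM)$ has finite degree, $u=0$ on~$\E$, and $u\circ\rho=u$ on~$\Rf$, then
\[
\norm{\vd Xu}^2-(n-1)\norm{Xu}^2\geq(1-\beta^{-1})\norm{X\vd u}^2+c\beta^{-1}\norm{\vd u}^2.
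\]
\end{lemma}

\begin{proof}
We may view~$u$ as an~$H^1$ section of a vector bundle of finite rank over~$M$, and every term is continuous in the~$H^1$ norm.
The boundary conditions say that the trace of~$u$ lies in a smooth subbundle.
Near the boundary, the component of~$u$ complementary to this subbundle has zero trace and can be approximated by smooth sections vanishing there.
So we may assume that~$u$ is smooth.

Put $Z=\vd u$.
By~\eqref{eq:pestov} it suffices to prove $Q_\beta(Z)\geq c\norm Z^2$.
We have $Z=0$ on~$\E$ and $Z\circ\rho=\rho Z$ on~$\Rf$, so~$Z$ restricts to a normal field along each regular ray.
On the escaping set we integrate $I_\beta(Z)\geq c\int\abs Z^2$ over the rays, using Santal\'o's formula.
On the trapped set we apply $\beta$-positivity to $\chi(t/T)Z(\phi_tz)$, where $\chi\in C_c^\infty(\R)$ and $\int\chi^2=1$.
We integrate in~$z$, divide by~$T$, and let $T\to\infty$; the terms containing~$\chi'$ disappear.
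In both cases reflections are counted by the flux measure, which has density $\abs{\ip v\nu}$ on the half of $SM|_\Rf$ where $\ip v\nu>0$.
This turns the terms~$B$ into the integral of $2\kappa(TZ,TZ)$ over that half.
As $\kappa(TZ,TZ)$ is invariant under~$\rho$, the two inequalities add up to $Q_\beta(Z)\geq c\norm Z^2$.
\end{proof}

\subsection{The degree of the solution}

\begin{proof}[Proof of lemma~\ref{lma:degree}]
Each~$u_k$ is Lipschitz and satisfies the boundary conditions, and $u_k=0$ when $k-m$ is even.
Projecting the second formula of~\eqref{eq:comm} to degree~$l$ gives
\begin{equation}
\label{eq:div}
(\vdiv\hd u)_l=-(l+n-2)X_+u_{l-1}+lX_-u_{l+1},
\end{equation}
which is valid for all $u\in H^1(SM)$.
For $l>m$ the transport equation reads $X_-u_{l+1}=-X_+u_{l-1}$, and the right side of~\eqref{eq:div} is $-(2l+n-2)X_+u_{l-1}$.
Bessel's inequality now yields
\begin{equation}
\label{eq:sum}
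\sum_{l>m}\norm{X_+u_{l-1}}^2\leq\sum_{l>m}\lambda_l^{-1}\norm{(\vdiv\hd u)_l}^2\leq\norm{\hd u}^2<\infty.
\end{equation}

For large~$N$, let $\chi_k=\min(1,\max(2-k/N,0))$ and $u^N=\sum_{k>m}\chi_ku_k$.
Then $Xu^N=p+e^N$, where $p=X_-u_{m+1}$ has degree~$m$ and
\[
e^N=\sum_{l\geq m+2}(\chi_{l-1}-\chi_{l+1})X_+u_{l-1}.
\]
The coefficients are at most~$2/N$, and they vanish unless $N\leq l\leq2N$.
By~\eqref{eq:sum}, both~$e^N$ and~$\vd e^N$ tend to zero in~$L^2$.
Since $\lambda_m-(n-1)=(m-1)(m+n-1)$, lemma~\ref{lma:Q} gives
\begin{equation}
\label{eq:final}
(m-1)(m+n-1)\norm p^2+o(1)\geq(1-\beta_m^{-1})\norm{X\vd u^N}^2+c\beta_m^{-1}\norm{\vd u^N}^2.
\end{equation}
If $m\leq1$, then $\beta_m=1$ and it follows at once that $\norm{\vd u^N}\to0$.

Let $m\geq2$.
By~\eqref{eq:comm}, and by~\eqref{eq:div} applied to~$u^N$,
\[
(X\vd u^N,\vd p)=(\vd Xu^N,\vd p)+(\vdiv\hd u^N,p)=(\lambda_m+m)\norm p^2.
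\]
The Cauchy--Schwarz inequality then gives the bound from~\cite{PSU}:
\[
\norm{X\vd u^N}^2\geq\frac{m(m+n-1)^2}{m+n-2}\norm p^2.
\]
Since
\[
1-\beta_m^{-1}=\frac{(m-1)(m+n-2)}{m(m+n-1)},
\]
the first term on the right of~\eqref{eq:final} is at least $(m-1)(m+n-1)\norm p^2$.
So $\norm{\vd u^N}\to0$ in this case as well.
As $\norm{\vd u^N}^2\geq\lambda_k\norm{u_k}^2$ for $m<k\leq N$, we conclude that $u_k=0$ for all $k>m$, and $u_m=0$ by parity.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFP} L.~Ambrosio, N.~Fusco, and D.~Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{CS} C.~B. Croke and V.~A. Sharafutdinov, Spectral rigidity of a compact negatively curved manifold, \emph{Topology} 37 (1998), 1265--1273.

\bibitem{Eskin} G.~Eskin, Inverse boundary value problems in domains with several obstacles, \emph{Inverse Problems} 20 (2004), 1497--1516.

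\bibitem{FL} D.~Finamore and M.~Leguil, A CAT(0)-approach to the marked length spectral rigidity of Sinai billiards, arXiv:2510.18983.

\bibitem{G} C.~Guillarmou, Lens rigidity for manifolds with hyperbolic trapped sets, \emph{J. Amer. Math. Soc.} 30 (2017), 561--599.

\bibitem{GK} V.~Guillemin and D.~Kazhdan, Some inverse spectral results for negatively curved $n$-manifolds, \emph{Proc. Sympos. Pure Math.} 36 (1980), 153--180.

\bibitem{I} J.~Ilmavirta, \emph{On the broken ray transform}, PhD thesis, University of Jyv\"askyl\"a, 2014, arXiv:1409.7500.

\bibitem{IP} J.~Ilmavirta and G.~P. Paternain, Broken ray tensor tomography with one reflecting obstacle, \emph{Comm. Anal. Geom.} 30 (2022), arXiv:1805.04947.

\bibitem{IS} J.~Ilmavirta and M.~Salo, Broken ray transform on a Riemann surface with a convex obstacle, \emph{Comm. Anal. Geom.} 24 (2016), 379--408.

\bibitem{JKR} S.~R. Jathar, M.~Kar, and J.~Railo, Broken ray transform for twisted geodesics on surfaces with a reflecting obstacle, arXiv:2306.17604.

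\bibitem{JR} S.~R. Jathar and J.~Railo, Survey on broken ray transforms, arXiv:2410.04908.

\bibitem{K} A.~Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, \emph{Publ. Math. IH\'ES} 51 (1980), 137--173.

\bibitem{Li} A.~N. Liv\v sic, Cohomology of dynamical systems, \emph{Math. USSR Izv.} 6 (1972), 1278--1301.

\bibitem{Ma} R.~Ma\~n\'e, Lagrangian flows: the dynamics of globally minimizing orbits, \emph{Bol. Soc. Brasil. Mat.} 28 (1997), 141--153.

\bibitem{PSU} G.~P. Paternain, M.~Salo, and G.~Uhlmann, Invariant distributions, Beurling transforms and tensor tomography in higher dimensions, \emph{Math. Ann.} 363 (2015), 305--362.

\bibitem{SC} Ya.~G. Sinai and N.~I. Chernov, Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls, \emph{Russian Math. Surveys} 42 (1987), 181--207.

\bibitem{UV} G.~Uhlmann and A.~Vasy, The inverse problem for the local geodesic ray transform, \emph{Invent. Math.} 205 (2016), 83--120.

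\bibitem{Loc1} \emph{Tensor tomography from two local theorems}, preprint, arXiv:2612.35865.

\bibitem{Loc2} \emph{Local and global lens rigidity and tensor tomography on Riemannian surfaces}, preprint, arXiv:2612.40316.

\end{thebibliography}

\end{document}
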